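\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{difficulty}[theorem]{The difficulty}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\LL}{\mathbb L}
\newcommand{\DD}{\mathbb D}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ep}{\varepsilon}
\newcommand{\ratmap}{\dashrightarrow}
\newcommand{\NEb}{\overline{\operatorname{NE}}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Div}{Div}
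\DeclareMathOperator{\Sing}{Sing}

\begin{document}

\title[Equivariant MMP for arbitrary endomorphisms]
{Equivariant minimal model program for arbitrary endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a bounded iterate of a surjective endomorphism of a $\Q$-factorial log terminal projective variety descends along every minimal model program, unless the endomorphism has as a factor an automorphism of infinite order on the N\'eron--Severi group. The dimension is arbitrary, and no positivity of the endomorphism is assumed. In all cases, some minimal model program is equivariant after iteration and ends with an endomorphism which is \'etale in codimension one.
\end{abstract}

\subjclass[2020]{14E30, 14E20, 32H50}
\keywords{surjective endomorphism, equivariant minimal model program, extremal ray}
\maketitle

\section{Introduction}

Varieties are complex and projective, and endomorphisms are surjective. Our subject is the following problem. Given an endomorphism $f : X \to X$ and a minimal model program (MMP) starting from $X$, does a power of $f$ induce an endomorphism of every variety in the program?

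For non-isomorphic endomorphisms of smooth surfaces, a positive answer comes from Nakayama \cite{Na02}. D.-Q. Zhang \cite[Theorem 1.1]{Zh} gave a positive answer for polarized endomorphisms of $\Q$-factorial log terminal varieties of dimension $3$ or $4$. Meng and Zhang \cite{MZ18} removed the restriction on the dimension. Meng \cite{Me} treated {\it int-amplified} $f$, for which all eigenvalues of $f^*|N^1(X)$ have modulus $>1$. It is even enough that $X$ has some int-amplified endomorphism, since $X$ then has only finitely many contractible extremal rays; see \cite{MZ20}, and \cite{CL} for a quantitative version. Without such positivity, Fano contractions are equivariant by Fujimoto and Nakayama \cite[Appendix]{Zh}. For a non-isomorphic endomorphism of a smooth threefold, Meng and Zhang \cite{MZ23} proved that every birational MMP is equivariant after iteration, unless an iterate has a factor of dimension $1$ or $2$ with the same first dynamical degree.

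For automorphisms the answer is negative \cite[Appendix]{Zh}. We prove that, in every dimension, automorphisms are the only obstruction.

By a {\it negative ray} of a normal variety $X$ we mean an extremal ray $R \subset \NEb(X)$ with $(K_X+\Delta) . R<0$ for some effective $\Q$-divisor $\Delta$ such that $(X,\Delta)$ is log canonical. A {\it step} is the divisorial contraction, the flip, or the Fano contraction of a negative ray.

\begin{theorem}\label{main}
Let $X$ be a $\Q$-factorial variety with only log terminal singularities, and $f$ any endomorphism of $X$. There is an integer $s>0$, depending only on the Picard number $\rho(X)$, such that at least one of the following holds.
\begin{itemize}
\item[(1)] For every finite sequence of steps $X = X_0 \ratmap X_1 \ratmap \cdots \ratmap X_r$, the power $f^s$ induces a holomorphic endomorphism of each $X_i$.
\item[(2)] There are a dominant rational map $\psi : X \ratmap Y$ to a smooth variety and an automorphism $g$ of $Y$, such that $\psi \circ f = g \circ \psi$ and $g^*|N^1(Y)$ has infinite order.
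\end{itemize}
\end{theorem}

In (2) we have $\dim Y \ge 2$, and $\dim Y<\dim X$ when $\deg f>1$. So (1) holds, for instance, for every primitive endomorphism of degree $>1$.

What governs the problem is whether the eigenvalues of $f^*$ are algebraic units. Let $U^1(X) \subseteq N^1(X)$ and $U_1(X) \subseteq N_1(X)$ be the largest stable subspaces on which all eigenvalues of $f^*$, respectively $f_*$, are algebraic units. We call a ray a {\it unit ray} if it is spanned by a class in $U_1(X)$. We call it {\it expanding} if a power of $f_*$ acts on it as multiplication by an integer $q \ge 2$.

\begin{theorem}\label{rays}
Let $f$ be an endomorphism of a normal variety $X$. Then we have:
\begin{itemize}
\item[(1)] Every negative ray of $X$ is either a unit ray or expanding.
\item[(2)] Only finitely many negative rays are expanding.
\end{itemize}
\end{theorem}

An int-amplified $f$ has $U^1(X)=0$, because every unit has a conjugate of modulus $\le 1$. For such $f$, Theorem \ref{rays} is the finiteness theorem of \cite{MZ20} for negative rays; see also \cite[Theorem 1.4]{Zh}.

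If we are free to choose the MMP, there is no exception at all.

\begin{theorem}\label{tower}
Let $X$ and $f$ be as in Theorem $\ref{main}$. After iteration of $f$, there is a sequence of steps $X = X_0 \ratmap \cdots \ratmap X_r$ such that:
\begin{itemize}
\item[(1)] $f$ induces an endomorphism $f_i$ of each $X_i$, and each step belongs to a $K_{X_i}$-negative expanding ray.
\item[(2)] $f_r$ is \'etale in codimension one, and $U^1(X_r) \cong U^1(X)$ equivariantly.
\item[(3)] If no eigenvalue of $f^*|N^1(X)$ is an algebraic unit, then $X_r$ is $Q$-abelian $($possibly a point$)$.
\end{itemize}
\end{theorem}

The exceptional case of Theorem \ref{main} can be read off from the matrix of $f^*$.

\begin{theorem}\label{factor}
Let $X$ and $f$ be as in Theorem $\ref{main}$. Then case $(2)$ of that theorem occurs if and only if $f^*|U^1(X)$ has infinite order.
\end{theorem}

\begin{remark}
(1) Case (2) of Theorem \ref{main} cannot be dropped, even if $\deg f>1$. Let $g$ be an automorphism of a rational surface $S$ with a non-periodic $(-1)$-curve $C$, as in \cite[Appendix]{Zh}. Let $f$ be the product of $g$ and any endomorphism of $\PP^m$. No power of $f$ descends along the contraction of $C \times \PP^m \subset S \times \PP^m$. The two cases are not exclusive, as automorphisms of abelian surfaces show.

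(2) The alternative in \cite{MZ23} for smooth threefolds concerns dynamical degrees. It differs from ours, and we do not claim to recover it.
\end{remark}

\begin{difficulty}
In \cite{Zh}, \cite{MZ18} and \cite{Me}, the positivity of $f$ makes the exceptional locus periodic. In general this locus may have a Zariski dense orbit. We reduce to a finite field, where it is covered by totally periodic subvarieties, and then compare $p$-adic sizes of intersection numbers. This gives Theorem \ref{rays} (1).

The second task is to turn a non-periodic unit ray into a factor of $f$. For a flipping ray there is no exceptional divisor to start from. Theorem \ref{tower} reduces us to \'etale endomorphisms, and there we construct divisors with the help of a linear representation of $\pi_1(X)$. Unlike the structure theory of \'etale endomorphisms in \cite{NZ}, this uses no form of abundance.
\end{difficulty}

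Theorem \ref{rays} allows log canonical singularities, but our proof of Theorem \ref{factor} does not. We leave the following open.

\begin{question}
Does Theorem $\ref{main}$ hold for $\Q$-factorial log canonical $X$?
\end{question}

\section{Preliminary results}

\begin{setup}\label{conv}
{\bf Conventions}
\end{setup}

We follow \cite{KM} for the MMP. A finite morphism is {\it quasi-\'etale} if it is \'etale in codimension one. A normal variety is {\it $Q$-abelian} if it has an abelian variety as a quasi-\'etale cover. The spaces $N^1(X)$ and $N_1(X)$ have rational coefficients. A class in $N^1(X)$ is {\it integral} if it is the class of a line bundle.

Endomorphisms are finite. A finite surjection of integral noetherian schemes with normal target is universally open \cite[14.4.4]{EGA}. In particular, every component of the preimage of an irreducible closed set maps onto that set. So if $f$ is a finite surjective self-map of a normal integral scheme and $E = f^{-1}(E)$ is closed, then $f^{-1}$ permutes the irreducible components of $E$.

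Let $T$ be an automorphism of a $\Q$-vector space which is killed by a monic integral polynomial. Factor the polynomial as $\chi_u\chi_v$, where $\chi_u$ collects the roots which are units. The space is the direct sum of its {\it unit part} $\ker \chi_u(T)$ and its {\it non-unit part} $\ker \chi_v(T)$. This decomposition is preserved by equivariant maps and does not change under iteration. On the unit part, $T^{-1}$ is an integral polynomial in $T$.

For an endomorphism $f$ of a normal variety $X$, this applies to $N^1(X)$, $N_1(X)$ and $\Pic(X)_{\Q}$. Indeed, $f^*$ is injective on $N^1(X)$ and is an isogeny of the abelian variety $\Pic^0(X)$. So it is bijective on $\Pic(X)_{\Q}$, and a monic integral polynomial in $f^*$ kills $\Pic(X)$. We write $H^u$ for the component in $U^1(X)$ of a class $H$. The unit part of $N^1(X)$ is orthogonal to the non-unit part of $N_1(X)$, and vice versa.

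For an $e$-cycle $Z$, let $P_Z$ be the polynomial $D \mapsto D^e . Z$ on $N^1(X)$. We let $f$ act on polynomials by $(TP)(D) = P(f^*D)$, so that $TP_Z = P_{f_*Z}$.

\begin{setup}\label{slopes}
{\bf Slopes}
\end{setup}

Fix a prime $p$, with valuation $v_p$. Let $T$ be an automorphism of a finite-dimensional $\Q$-vector space, and $z \ne 0$ a vector. The {\it slopes} of $z$ are the $p$-adic valuations of the eigenvalues of $T$ on the span of the $T^m z$. Let $\sigma^-(z)$ be the least slope and $\sigma^+(z)$ the greatest. We say $z$ is {\it pure} if they agree.

Let $\nu(z)$ be the least valuation of the coordinates of $z$ in a fixed basis. The Jordan form over $\overline{\Q}_p$ gives
\begin{equation}\label{lim}
\sigma^-(z) = \lim_{m \to \infty} \frac{\nu(T^m z)}{m}, \qquad
\sigma^+(z) = -\lim_{m \to \infty} \frac{\nu(T^{-m} z)}{m}.
\end{equation}
We shall use three consequences.
\begin{itemize}
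\item[(a)] By Gauss's lemma, $\sigma^-$ and $\sigma^+$ are additive on products of polynomials. So every factor of a pure polynomial is pure.
\item[(b)] A nonzero value of an equivariant multilinear map at pure vectors is pure, and its slope is the sum of their slopes.
\item[(c)] Suppose $T$ maps a lattice into itself. Then $z$ is in the unit part if and only if its slopes vanish for every $p$. This holds if all $T^{-m}z$ lie in the lattice.
\end{itemize}

\medskip
The next lemma is a uniform version of the weak dynamical Mordell--Lang theorem (cf. \cite{BGT}).

\begin{lemma}\label{sparse}
Let $f$ be a finite self-map of a finite-dimensional noetherian scheme, $B$ a closed subset, and $\ep>0$. There are a constant $c$ and a finite union $\Pi$ of orbits of periodic irreducible closed subsets of $B$, with the following property. If the orbit of a point $y$ does not meet $\Pi$, then
$$\#\{0 \le j \le m \mid f^j(y) \in B\} \le \ep m + c \quad \text{for all } m.$$
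\end{lemma}

\begin{proof}
We use noetherian induction on $B$, and may assume $B$ irreducible. If $B$ is periodic, let $\Pi$ be its orbit. Otherwise take $k>2/\ep$. Then $B' = \bigcup_{i=1}^k (B \cap f^{-i}(B))$ is a proper closed subset of $B$. Two visits of an orbit to $B \setminus B'$ are more than $k$ steps apart. Now apply the induction hypothesis to $B'$ and $\ep/2$.
\end{proof}

A negative ray $R$ has a contraction $\pi : X \to Y$ with connected fibres, and every line bundle of degree zero on $R$ is the pullback of a line bundle on $Y$ \cite[Theorem 1.1]{Fu}. Let $E(R)$ be the union of the positive-dimensional fibres of $\pi$. The lemma below adapts \cite[Lemmas 2.11, 2.12 and 3.6]{Zh}.

\begin{lemma}\label{ext}
Let $f$ be an endomorphism of a normal variety $X$, and $R$ a negative ray with contraction $\pi : X \to Y$. Then we have:
\begin{itemize}
\item[(1)] $R' = f_*R$ is a negative ray. Its contraction $\pi' : X \to Y'$ satisfies $\pi' \circ f = h \circ \pi$ for a finite surjection $h : Y \to Y'$.
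\item[(2)] $f$ maps each fibre of $\pi$ onto a fibre of $\pi'$. Hence $f^{-1}(E(R')) = E(R)$.
\item[(3)] Suppose $X$ is $\Q$-factorial and $R'=R$. Let $X \ratmap X_1$ be the step of $R$. Then $X_1$ is $\Q$-factorial, $f$ induces an endomorphism of $X_1$, and $N^1(X_1)$ embeds equivariantly in $N^1(X)$. The image is $N^1(X)$ for a flip, and $R^{\perp}$ otherwise.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Since $f_*$ is an automorphism of $\NEb(X)$, the ray $R'$ is extremal. Let $(X,\Delta)$ be log canonical with $(K_X+\Delta).R<0$. By \ref{conv}, $K_X+\Delta$ is $\Q$-linearly equivalent to a pullback by $f$. In this situation \cite[Lemma 1.1]{FG} gives a log canonical pair $(X,\Delta')$ with $K_X+\Delta \sim_{\Q} f^*(K_X+\Delta')$. So $R'$ is negative. The morphisms $\pi$ and $\pi' \circ f$ contract the same curves, and this gives $h$.

(2) A fibre of $\pi$ is open and closed in $f^{-1}(F)$ for a fibre $F$ of $\pi'$. Its image is thus open and closed in the connected set $F$.

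(3) For the $\Q$-factoriality and for $N^1(X_1)$, see \cite[3.36, 3.37]{KM}. By (1), only a flip $X_1 = X^+$ needs an argument. For any divisor $D$ with $D.R<0$, the flip is the unique small projective modification of $Y$ on which the transform $D^+$ of $D$ is relatively ample. Let $X'$ be the normalization of the main component of $X^+ \times_{Y,h} Y$. It is finite over $X^+$ and small over the second factor. The pullback of $D^+$ is relatively ample, and it is the transform of $f^*D$. As $f^*D.R<0$, we get $X' = X^+$.
\end{proof}

\begin{lemma}\label{period}
Let $f$ be an endomorphism of a normal variety $X$. Let $s$ be the least common multiple of the orders of the roots of unity of degree $\le \rho(X)^2$ over $\Q$. Let $f'$ be an endomorphism of a normal variety $X'$, all of whose eigenvalues on $N^1(X')$ are eigenvalues of $(f^s)^*|N^1(X)$. Then $f'_*$ fixes every periodic ray of $\NEb(X')$.
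\end{lemma}

\begin{proof}
A generator of the ray is killed by $(f'_*)^m - c$ for some $m, c>0$. So it is a sum of eigenvectors, and the ratios of their eigenvalues are roots of unity. These eigenvalues have the form $\lambda^s$, with $\lambda$ an eigenvalue of $f^*$. A ratio $\lambda/\lambda'$ has degree $\le \rho(X)^2$, so all the $\lambda^s$ coincide. Their common value is positive because $f'_*$ preserves $\NEb(X')$.
\end{proof}

\begin{lemma}\label{cover}
Let $f$ be a quasi-\'etale endomorphism of a normal variety $X$.
\begin{itemize}
\item[(1)] Every quasi-\'etale cover of $X$ is dominated by a Galois quasi-\'etale cover $X' \to X$ such that $f$ lifts to an endomorphism $f'$ of $X'$.
\item[(2)] If $X$ is log terminal, we can choose $X'$ so that $f'$ is \'etale.
\item[(3)] An \'etale endomorphism of any variety lifts to an \'etale endomorphism of a projective resolution.
\end{itemize}
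\end{lemma}

\begin{proof}
(1) By purity, $f^{-1}(X_{\rm reg}) \subseteq X_{\rm reg}$, and the complement has codimension $\ge 2$. So $f$ induces an endomorphism of the finitely generated group $\pi_1(X_{\rm reg})$. The intersection of all subgroups of index $\le m$ is normal, has finite index, and is preserved by every endomorphism. Take the corresponding normal cover for large $m$.

(2) By \cite[Theorem 1.5]{GKP}, $X$ has a quasi-\'etale cover $X''$ all of whose quasi-\'etale covers are \'etale. Let $X'$ dominate $X''$. Both $X' \to X''$ and its composite with $f'$ are \'etale, hence so is $f'$.

(3) Use a resolution which commutes with smooth morphisms \cite[Theorem 3.36]{Ko07}.
\end{proof}

\begin{setup}\label{inv}
{\bf Functions and divisors which descend indefinitely}
\end{setup}

For an endomorphism $f$ of a normal variety $X$, with group of Weil divisors $\Div(X)$, set
$$\LL(f) = \bigcap_{m \ge 0} (f^m)^*\C(X), \qquad \DD(f) = \bigcap_{m \ge 0} (f^m)^*\Div(X).$$
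Neither changes under iteration, and $f^*$ is bijective on both.

A set of rational functions is {\it bounded} if their polar divisors have bounded degree. A set is bounded if and only if its pullback by a dominant rational map is. For one direction, dominate the polar divisors by hypersurface sections of bounded degree. For the other, restrict to a general multisection and push forward. We call $h \in \LL(f)$ {\it unbounded} if $\{(f^*)^j h \mid j \in \Z\}$ is not bounded.

\begin{lemma}\label{Lf}
\begin{itemize}
\item[(1)] Case $(2)$ of Theorem $\ref{main}$ occurs if and only if $\LL(f)$ has an unbounded element.
\item[(2)] Let $\tau : X' \to X$ be a finite Galois cover with group $\Gamma$, and $f'$ a lift of $f$. Then $\Gamma$ preserves $\LL(f')$, and $\LL(f')^{\Gamma} = \tau^*\LL(f)$. If $\tau$ is \'etale, the same holds for $\DD$.
\item[(3)] In $(2)$, if $\LL(f')$ has an unbounded element, then so has $\LL(f)$.
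\end{itemize}
\end{lemma}

\begin{proof}
(1) Given $(Y,g)$, we have $\C(Y) \subseteq \LL(f)$. Some very ample class on $Y$ has an infinite orbit, and a function whose polar divisor lies in this class is unbounded.

For the converse, let $\LL'$ be the algebraic closure of $\LL = \LL(f)$ in $\C(X)$. The fields $f^*\LL' \subseteq \LL'$ have the same finite degree over $f^*\LL = \LL$. So they are equal, and $\LL' = \LL$. Thus $\LL$ defines a map $X \ratmap Y$ whose general fibres have irreducible closures $X_y$, and $f$ induces a birational self-map $g$ of $Y$.

As in the usual Chow reduction, take for $Y$ the normalization of the closure of $\{[X_y]\}$ in the Chow variety of $X$. Pushing forward the universal cycle gives a morphism $y \mapsto f_*[X_y]$ from $Y$ to the Chow variety \cite[Chapter I]{Ko96}. Generically it equals $y \mapsto (\deg f)[X_{g(y)}]$. Since $y \mapsto (\deg f)[X_y]$ is finite and $Y$ is normal, $g$ is a morphism. A birational endomorphism of a normal variety is an automorphism. Replace $Y$ by an equivariant resolution. If $g^*|N^1(Y)$ had finite order, no element of $\LL = \C(Y)$ would be unbounded.

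(2) For $\gamma \in \Gamma$, both $f'$ and $f' \circ \gamma$ lift $f$. So $f' \circ \gamma = \gamma' \circ f'$ for some $\gamma' \in \Gamma$, that is, $\gamma^* f'^* = f'^* \gamma'^*$. Hence $\Gamma$ preserves $\LL(f')$. Moreover, conjugation by $f'^*$ maps the finite image of $\Gamma$ in $\Aut \LL(f')$ into itself, and therefore onto itself. So $f'^*$ is bijective on $\LL(f')^{\Gamma}$, which gives the equality. The proof for divisors is identical.

(3) Let $h \in \LL(f')$ be unbounded. By (2), the coefficients of $\prod_{\gamma}(t-\gamma^*h)$ lie in $\LL(f)$. The polar divisor of a root of a monic polynomial is at most the sum of the polar divisors of the coefficients. Applying this to all $(f'^*)^j h$, we see that one coefficient is unbounded.
\end{proof}

The rest of this section concerns \'etale endomorphisms. The splitting of $G$ in the next proof is due to Reid \cite{Re}. Contraction groups have been applied to finite-index self-embeddings of groups in \cite{HLL}.

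\begin{proposition}\label{rep}
Let $f$ be an \'etale endomorphism of a smooth variety $X$. There is a finite-dimensional complex representation $\theta$ of $\pi_1(X)$ with the following property. If $\iota : C \to X$ is a morphism from a smooth curve and $\theta$ is trivial on $\pi_1(C)$, then $\iota_*[C] \in U_1(X)$.
\end{proposition}

\begin{proof}
{\bf Step 1}. Let $G$ be the profinite completion of $\pi_1(X)$. After the choice of a path, $f$ induces an injective endomorphism $\varphi$ of $G$ with open image. As in Lemma \ref{cover}, $G$ is the inverse limit of finite quotients on which $\varphi$ acts. So $e = \lim \varphi^{k!}$ exists and is an idempotent endomorphism. Thus
$$G = G_0 \rtimes G_1, \qquad G_0 = \ker e, \quad G_1 = e(G).$$
Here $\varphi(G_1) = G_1$, the subgroup $\varphi(G_0)$ is open in $G_0$, and $\varphi^k(x) \to 1$ for all $x \in G_0$.

The direct limit $\widetilde{G}_0$ of $G_0$ under $\varphi$ is a totally disconnected locally compact group, with $G_0$ as an open subgroup. The map $\varphi$ extends to a contractive automorphism of it. The conjugation action of $G_1$ extends too, because $\varphi(G_1) = G_1$. By \cite[Theorem B]{GW} and the remark following that theorem,
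$$\widetilde{G}_0 = \operatorname{tor}(\widetilde{G}_0) \times \prod_p D_p.$$
Here the first factor is the closed subgroup of all torsion elements, the product is finite, and $D_p$ is the group of $\Q_p$-points of a unipotent algebraic group.

Continuous automorphisms of $\prod D_p$ preserve each factor and come from automorphisms of its Lie algebra. Dividing by the torsion, we obtain a homomorphism
$$G \longrightarrow \prod_p \big(D_p \rtimes \Aut(\operatorname{Lie} D_p)\big).$$
Its kernel lies in $G_t \rtimes G_1$, where $G_t = G_0 \cap \operatorname{tor}(\widetilde{G}_0)$. Each factor of the target is a linear group over $\Q_p$. Choosing embeddings $\Q_p \subset \C$, we get a representation of $G$ with the same kernel. Let $\theta$ be its restriction to $\pi_1(X)$.

{\bf Step 2}. Let $p$ be any prime, and let $c \in H^2(X,\Z_p)$ satisfy $(f^k)^*c \to 0$. We show that $c . \iota_*[C] = 0$.

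By the Hochschild--Serre sequence, $H^2(G,\Z/p^i)$ is the subgroup of $H^2(X,\Z/p^i)$ consisting of the classes killed by a finite \'etale cover. It therefore contains $c \bmod p^i$. Since $G$ and $G_1$ are topologically finitely generated, their continuous $H^2$ with coefficients in $\Z_p$ is the limit of those with coefficients in $\Z/p^i$. So $c$ comes from a class $\tilde c \in H^2_{\rm cont}(G,\Z_p)$. We have $e^*\tilde c = \lim (\varphi^{k!})^*\tilde c = 0$. As $e$ is the identity on $G_1$, the class $\tilde c$ vanishes on $G_1$.

Now regard all groups as abstract groups. The compact torsion group $G_t$ is locally finite by \cite{Ze}, so it has no rational homology in positive degrees. Hence the restriction $H^2(G_t \rtimes G_1,\Q_p) \to H^2(G_1,\Q_p)$ is bijective, and $\tilde c$ vanishes rationally on $G_t \rtimes G_1$. Since $\pi_1(C)$ maps into this group, $\iota^*c = 0$ in $H^2(C,\Q_p)$.

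Thus $\iota_*[C]$ is orthogonal to the part of $N^1(X) \otimes \Q_p$ of positive slope, for every $p$. By \ref{slopes}(c) it lies in $U_1(X)$.
\end{proof}

We call a rational function {\it periodic} if a power of $f^*$ fixes it. On an equivariant generically finite cover of $X$, the minimal polynomial over $\C(X)$ of a periodic function has periodic coefficients. So if all periodic functions on $X$ are constant, the same is true on such a cover.

\begin{proposition}\label{basechange}
Let $f$ be an \'etale endomorphism of a smooth variety $X$ on which all periodic functions are constant. After lifting $f$ to a Galois \'etale cover of $X$, there are a fibration $b : X \to B$ onto an abelian variety and an isogeny $g : B \to B$ such that:
\begin{itemize}
\item[(1)] $b \circ f = g \circ b$, and this square is cartesian.
\item[(2)] No eigenvalue of $g$ on $H_1(B,\Z)$ is a unit, and $\bigcup_m \ker g^m$ is Zariski dense in $B$.
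\item[(3)] Every curve in a fibre of $b$ has its class in $U_1(X)$.
\end{itemize}
\end{proposition}

\begin{proof}
First, no \'etale cover $X'$ of $X$ has a dominant rational map $\psi$ to a positive-dimensional variety of general type. Indeed, we may assume that $f$ lifts to an endomorphism $f'$ of $X'$. There are only finitely many maps $\psi \circ f'^i$ by \cite{KO}, so $\psi$ would give nonconstant periodic functions.

This has two consequences. A normal variety finite over an abelian variety has an \'etale cover which is the product of an abelian variety and a variety of general type \cite[Theorem 13]{Ka81}. So the Albanese map of every \'etale cover of $X$ is surjective with connected fibres. Next, by \cite[Th\'eor\`eme 4 and \S 2.2]{CCE}, a linear representation of $\pi_1$ factors, after an \'etale cover, through the fundamental group of a meromorphic quotient which is a smooth torus fibration over a variety of general type. In our case the base must be a point. So every linear representation has torsion-free abelian image on some \'etale cover.

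By Lemma \ref{cover}, we may assume that the irregularity of $X$ is maximal among its \'etale covers. Let $a : X \to A$ be the Albanese map, and $g_A$ the endomorphism of the variety $A$ induced by $f$. On some \'etale cover $X'$, the representation $\theta$ of Proposition \ref{rep} factors through $\pi_1(\Alb X')$. Since $\Alb X' \to A$ is an isogeny, every curve contracted by $a$ has its class in $U_1(X)$. So for $H$ ample, $H^u$ is numerically equivalent to $H$ on every fibre of $a$.

Let $F$ be a general fibre, and $\delta$ the degree of $F \to f(F)$. Then $P_F(H^u) \ne 0$ and $TP_F = \delta P_F$. As $f^*$ is bijective on the integral classes of $U^1(X)$, we get $\delta = 1$. So $\deg f = \deg g_A$. The map $X \to X \times_{A,g_A} A$ between connected \'etale covers of $X$ is therefore an isomorphism.

Let $A_u \subseteq A$ be the abelian subvariety corresponding to the unit part of $H_1(A,\Q)$. Set $B = A/A_u$, and let $g$ be the induced endomorphism. It has no unit eigenvalue, so it has a fixed point, which we take as the origin. The linear part of $g_A$ is an automorphism of $A_u$. So $g_A$ is the base change of $g$, and (1) follows.

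The Zariski closure $B'$ of $\bigcup \ker g^m$ satisfies $g^{-1}(B') = B'$. So $g$ induces an automorphism of $B/B'$, which forces $B' = B$. This proves (2). By (1), a curve in a fibre of $b$ is the isomorphic image of a curve under $f^m$, for every $m$. So (3) follows from \ref{slopes}(c).
\end{proof}

\begin{lemma}\label{span}
Let $f$ be an \'etale endomorphism of a smooth variety $X$ on which all periodic functions are constant. Then the unit part of $\Pic(X)_{\Q}$ is contained in the image of $\DD(f)_{\Q}$.
\end{lemma}

\begin{proof}
By averaging and Lemma \ref{Lf} (2), we may pass to the cover in Proposition \ref{basechange}. For $H$ ample, $H^u$ is $b$-ample by part (3) of that proposition. So the unit part of $\Pic(X)_{\Q}$ is spanned by line bundles $L$ such that $b_*L \ne 0$ and $\chi_u(f^*)L$ is trivial. Such an $L$ is a pullback by $f^m$ for every $m$.

The cover $f^m$ is Galois with group $\Lambda_m \cong \ker g^m$. The commutative group $\Lambda = \bigcup \Lambda_m \subset \Aut(X)$ fixes the isomorphism class of $L$. It acts trivially on $N^1(X) = (f^m)^*N^1(X)$. So it lies in the algebraic group of automorphisms fixing an ample class. Its Zariski closure $\GG$ is commutative, fixes the isomorphism class of $L$, and acts on $B$ by translations. The action on $B$ is transitive by Proposition \ref{basechange} (2).

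Hence $b_*L$ is a translation-invariant vector bundle. Such a bundle is an iterated extension of members of $\Pic^0(B)$ \cite[Theorem 4.17]{Mu}. So $|L + b^*M| \ne \emptyset$ for some $M \in \Pic^0(B)$. The group $\GG$ acts on this projective space, and it has a finite orbit by Borel's fixed point theorem. The sum of the members of that orbit is a $\Lambda$-invariant divisor $D \sim k(L+b^*M)$, with $k>0$. Being $\Lambda$-invariant, $D$ lies in $\DD(f)$.

Let $\chi$ be the characteristic polynomial of $g$ on $H_1(B,\Z)$. Then $\chi(g^*)$ kills $\Pic^0(B)$, so $k\chi(f^*)L \sim \chi(f^*)D \in \DD(f)$. No root of $\chi$ is a unit, so $\chi(f^*)$ is bijective on the unit part of $\Pic(X)_{\Q}$. This gives the assertion.
\end{proof}

At the end of the next proof we obtain a function from a linear relation among divisors. This idea appears in \cite{Ca}, and in the use of $f$-prime divisors in \cite{MZ23}.

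\begin{theorem}\label{etale}
Let $f$ be an \'etale endomorphism of a smooth variety $X$ such that $f^*|U^1(X)$ has infinite order. Then $\LL(f)$ has an unbounded element.
\end{theorem}

\begin{proof}
The periodic functions form a finitely generated field $k$, algebraically closed in $\C(X)$. After iteration, $f^*$ is the identity on $k$. Let $X \ratmap S$ be the corresponding map, and $\Sigma \subset X \times S$ its graph. The preimage of $\Sigma$ under the finite \'etale map $f \times {\rm id}$ is reduced, all its components dominate $X$, and it agrees with $\Sigma$ generically. So it equals $\Sigma$, and $f$ lifts to an \'etale endomorphism of $\Sigma$. By Lemma \ref{cover} (3), we may assume that $X \to S$ is a morphism.

We claim that $U^1(X)$ lies in the span of the classes of $\DD(f)$. The geometric generic fibre $X_{\bar k}$ is smooth and connected, and its periodic functions are constant. As $\bar k$ is abstractly isomorphic to $\C$, Lemma \ref{span} applies to it. So an element $L$ of the unit part of $\Pic(X)_{\Q}$ is $\Q$-linearly equivalent on $X_{\bar k}$ to a member of $\DD(f_{\bar k})_{\Q}$. Average that divisor over its Galois conjugates and take the closure in $X$. We get $D \in \DD(f)_{\Q}$ such that $L-D$ is $\Q$-linearly equivalent to a divisor vertical over $S$.

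A vertical prime divisor is a component of the pullback of a hypersurface section of $S$. This pullback is fixed by $f^*$. So the component is fixed by a power of $f^*$, and lies in $\DD(f)$. The claim follows.

For $D \in \DD(f)$, the number of components of $(f^*)^{-m}D$ does not increase with $m$. Once it is constant, every component $E$ lies in $\DD(f)$, and all $E_j = (f^*)^{-j}E$ with $j \ge 0$ are prime divisors. By the claim and the hypothesis, the class of some such $E$ is not periodic. The $E_j$ are then numerically distinct, so their degrees are unbounded.

Let $\chi$ be a monic integral polynomial, of degree $m$ say, such that $\chi(f^*)$ kills $\Pic(X)$. Then
$$\chi(f^*)E_{j+m} = E_j + a_1E_{j+1} + \cdots + a_mE_{j+m} = -\operatorname{div}(h_j)$$
for some $h_j \in \C(X)$. We can scale the $h_j$ so that $f^*h_{j+1} = h_j$. Thus $h_0 \in \LL(f)$. It is unbounded because $h_j$ has a pole along $E_j$.
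\end{proof}

\section{Proof of Theorems}

We prove Theorems \ref{rays}, \ref{tower} and \ref{factor} in this order, and then deduce Theorem \ref{main}.

We begin with a formula which refines the use of top self-intersections by Fujimoto and Nakayama in \cite[Appendix]{Zh}. Let $\pi : X \to Y$ be the contraction of a negative ray $R$. Set $\ell = P_C$ for a curve $C$ in $R$, so that $\ker \ell = \pi^*N^1(Y)$. Let $Z \subseteq X$ be a subvariety, with $\dim \pi(Z) = a$ and $\dim Z = a+k$. Expanding $(\pi^*M+tH)^{a+k}.Z$ in $t$, with $H$ ample, we find
\begin{equation}\label{fact}
P_Z = \ell^k P', \qquad P'(\pi^*M) = \gamma \, (M^a . \pi(Z)) \quad \text{for } M \in N^1(Y),
\end{equation}
where $P'$ is a form of degree $a$ and $\gamma$ is a positive rational number. If $Z$ is an irreducible component of $E(R)$, then $k \ge 1$.

\begin{setup}
{\bf Proof of Theorem \ref{rays} (1)}
\end{setup}

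If $R$ is periodic, a power of $f_*$ acts on it by a positive integer, so $R$ is a unit ray or expanding. Assume that $R$ is not periodic. We show that it is a unit ray. For this we may replace $f$ by a power, and $R$ by $f^j_*R$.

Let $\pi_j : X \to Y_j$ be the contraction of $R_j = f^j_*R$. By Lemma \ref{ext} (2), the number of components of $E(R_j)$ does not increase with $j$, so we may assume it is constant. Then there are components $Z_j$ of $E(R_j)$ with
$$f^{-1}(Z_{j+1}) = Z_j \qquad (j \ge 0).$$
Let $W$ be a periodic subvariety of least dimension containing some $Z_j$. We may assume that $f(W) = W$ and $Z_0 \subseteq W$. Set
$$d = \deg(f|W), \quad S_j = \pi_j(Z_j), \quad b_j = \deg(Z_j \to Z_{j+1}), \quad c_j = \deg(S_j \to S_{j+1}).$$
Take $z \in Z_{j+1}$ general. By Lemma \ref{ext} (2), for each point of $S_j$ above $\pi_{j+1}(z)$, the fibre of $\pi_j$ over it contains a preimage of $z$. Hence
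\begin{equation}\label{cb}
1 \le c_j \le b_j \le \deg f.
\end{equation}

\begin{claim}\label{dens}
We have $b_j = c_j = d$ for all $j$ outside a set of density zero.
\end{claim}

\begin{proof}
{\bf Step 1}. Choose line bundles $L_1, \dots, L_{\rho}$ forming a basis of $N^1(X)$, with $L_1$ ample and the others pulled back from $Y_0$. Spread out $X$, $f$, $\pi_0$, $W$, $Z_0$ and the $L_i$ over a finitely generated subring of $\C$. After enlarging the ring, we get a normal integral projective model $\mathcal X$, a finite surjection $f : \mathcal X \to \mathcal X$, a morphism $\pi_0 : \mathcal X \to \mathcal Y$ of projective models, and integral closed subschemes $\mathcal Z \subseteq \mathcal W$. We may assume that the stated properties of the $L_i$, and the numerical relations expressing the $f^*L_i$ in this basis, hold on every fibre.

Set $\mathcal Z_j = f^j(\mathcal Z)$. Every component of $f^{-1}(\mathcal Z_{j+1})$ dominates $\mathcal Z_{j+1}$, and so meets the generic fibre. Hence $f^{-1}(\mathcal Z_{j+1}) = \mathcal Z_j$ for all $j$.

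Let $\mathcal B \subsetneq \mathcal W$ be a closed subset over whose complement $f|\mathcal W$ is \'etale of degree $d$. Fix $\ep>0$, and take $\Pi$ and $c$ from Lemma \ref{sparse}. Then $f(\Pi) = \Pi \ne \mathcal W$, so the components of $\Pi_{\C}$ are periodic and smaller than $W$. By the choice of $W$, no $\mathcal Z_j$ lies in $\Pi$. Apply the lemma to the generic point of $\mathcal Z$. As $\ep$ is arbitrary, the $j$ with $\mathcal Z_{j+1} \subseteq \mathcal B$ have density zero. For all other $j$ we have $b_j = d$.

{\bf Step 2}. Keep $\ep$ fixed, and take a closed point $x \in \mathcal Z \setminus \Pi$. Its residue field is finite, so its orbit is finite. Choose $r>0$ such that $x' = f^r(x)$ is fixed by $f^r$. For every $m \ge 1$ we have $x' \in \mathcal Z_{rm}$, and so $f^{-rm}(x') \subseteq \mathcal Z$. Since $f$ is open, the closure of the increasing union $\bigcup_m f^{-rm}(x')$ is its own preimage under $f^r$.

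Let $O$ be a component of this closure through $x$. It is an integral projective scheme over a finite field. After replacing $r$ by a multiple, we have
$$O \subseteq \mathcal Z, \qquad O \not\subseteq \Pi, \qquad f^{-r}(O) = O.$$
The sets $O_j = f^j(O)$ therefore satisfy $f^{-1}(O_{j+1}) = O_j$ and $O_j \not\subseteq \Pi$.

By means of the $L_i$, we regard $P_O$ as a nonzero polynomial on $N^1(X)$. It is an eigenvector of $T^r$, so $T^r$ permutes its linear factors up to scalars. If $\pi_0|O$ were not generically finite, then $\ell$ would divide $P_O$, and $R$ would be periodic. Hence $\pi_0|O$ is generically finite, of degree $e$ say.

{\bf Step 3}. For a geometric point $y$ of $\mathcal Z$, let $n_m(y)$ be the number of points of $\pi_0(f^{-m}(f^m(y)))$. If $y$ lies over the generic point of $O$, then so do all points of $f^{-m}(f^m(y))$. By Lemma \ref{sparse}, there are at least $d^{(1-\ep)m-c}$ of them. So
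$$n_m(y) \ge d^{(1-\ep)m-c}/e.$$
If $z$ is a geometric generic point of $Z_0$, then $\pi_0(f^{-m}(f^m(z)))$ lies in a geometric generic fibre of $S_0 \to S_m$. So $n_m(z) \le c_0 \cdots c_{m-1}$.

To compare the two, consider the scheme of pairs $(w,w') \in \mathcal Z \times \mathcal X$ with $f^m(w) = f^m(w')$. It is finite and universally open over $\mathcal Z$, being a base change of $f^m$. So its image in $\mathcal Z \times \mathcal Y$ is also finite and universally open over $\mathcal Z$. The number of geometric points in the fibres of such a morphism is lower semicontinuous \cite[15.5.1]{EGA}, and here this number is $n_m$. Thus
$$c_0 \cdots c_{m-1} \ge n_m(z) \ge n_m(y) \ge d^{(1-\ep)m-c}/e .$$
Letting $\ep \to 0$, we get $\liminf (c_0 \cdots c_{m-1})^{1/m} \ge d$. By \eqref{cb} and Step 1, the integers $c_j$ are bounded, and $c_j \le d$ outside a set of density zero. So the $j$ with $c_j<d$ have density zero too.
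\end{proof}

Fix a prime $p$, and write $P = P_{Z_0} = \ell^kP'$ as in \eqref{fact}, with $k \ge 1$.

\begin{claim}\label{pure}
The polynomial $P$ is pure of slope $v_p(d)$.
\end{claim}

\begin{proof}
We have $T^mP = b_0 \cdots b_{m-1}P_{Z_m}$, and $P_{Z_m}$ has integral coefficients. So $\sigma^-(P) \ge v_p(d)$ by Claim \ref{dens} and \eqref{lim}.

Lift $f|W$ to the normalization $\widetilde W$ of $W$. Choose a subvariety $\widetilde Z \subseteq \widetilde W$ mapping onto $Z_0$, with degree $t$ say. Give each component of $f^{-m}(\widetilde Z)$ the local topological degree of $f^m : \widetilde W \to \widetilde W$ at its general point as multiplicity. Since $\widetilde W$ is normal, the resulting integral cycle pushes forward to $d^m\widetilde Z$ under $f^m$. Its image $Z'$ in $X$ thus satisfies $T^mP_{Z'} = td^mP$. So $td^m\,T^{-m}P$ has integral coefficients, and $\sigma^+(P) \le v_p(d)$.
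\end{proof}

By \ref{slopes}(a), $\ell$ is pure of some slope $\sigma$, and $P'$ is pure of slope $v_p(d)-k\sigma$. We have $\sigma \ge 0$, since the eigenvalues of $f_*$ are algebraic integers. Consider the polynomial
$$Q(D,D') = P'\big(\ell(D')D - \ell(D)D'\big)$$
on $N^1(X) \oplus N^1(X)$. It is nonzero by \eqref{fact}. It is the value of an equivariant multilinear map at $P'$ and $a$ copies of $\ell$. So by \ref{slopes}(b), $Q$ is pure of slope
\begin{equation}\label{slopeQ}
v_p(d) - k\sigma + a\sigma.
\end{equation}

We now estimate this slope in another way. Write $T^m\ell = q_m\ell_m$, with $\ell_m$ a primitive integral linear form. Then $v_p(q_m)/m \to \sigma$. For integral $D$ and $D'$, the class $\ell_m(D')D - \ell_m(D)D'$ is integral and vanishes on $R_m$. It is therefore $\pi_m^*M$ for a {\it line bundle} $M$ on $Y_m$. By \eqref{fact} and the projection formula,
$$(T^mQ)(D,D') = q_m^a \, P'\big((f^m)^*\pi_m^*M\big) = \gamma \, q_m^a \, c_0 \cdots c_{m-1} \, (M^a . S_m).$$
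The last factor is a polynomial in $(D,D')$ with integral coefficients. By Claim \ref{dens} and \eqref{lim}, the slope of $Q$ is at least $a\sigma + v_p(d)$.

Comparing with \eqref{slopeQ}, we get $k\sigma \le 0$, so $\sigma = 0$. This holds for every $p$, so $R$ is a unit ray by \ref{slopes}(c). This proves Theorem \ref{rays} (1).

\begin{setup}
{\bf Proof of Theorem \ref{rays} (2)}
\end{setup}

By Lemma \ref{period}, we may assume that $f_*$ fixes every expanding negative ray $R$. Then $f^{-1}$ permutes the components of $E(R)$. Suppose there are infinitely many such rays.

Let $W$ be a periodic subvariety of least dimension which contains a component $Z_R$ of $E(R)$ for infinitely many of them. From now on we consider only these $R$. We may assume $f(W) = W$, and we set $d = \deg(f|W)$. The polynomial $P_W$ has finitely many linear factors. So by \eqref{fact}, after discarding finitely many rays, the contraction of each $R$ is generically finite on $W$. In particular $Z_R \ne W$.

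Let $r$ be the period of $Z_R$, and $b = \deg(f^r|Z_R)$. Then $b$ is an eigenvalue of $T^r$ on the polynomials of degree $\le \dim X$. So $b^{1/r}$ lies in a finite set independent of $R$. Apply Lemma \ref{sparse} to a proper closed subset $B \supseteq \Sing W$ of $W$, over whose complement $f|W$ is \'etale. By the choice of $W$, the set $\Pi$ contains $Z_R$ for only finitely many $R$. For the other $R$, at most $\ep r$ members of the orbit of $Z_R$ lie in $B$, and so
$$|\log b^{1/r} - \log d| \le \ep \log \deg f.$$
For small $\ep$ this forces $b = d^r$. After a further iteration, we thus obtain a ray $R$, on which $f_*$ acts by some $q \ge 2$, and a component $Z \subsetneq W$ of $E(R)$, such that
$$Z \not\subseteq \Sing W, \qquad f^{-1}(Z) = Z, \qquad \deg(f|Z) = \deg(f|W) = d.$$

The endomorphism $f^*$ of the regular local ring $\OO_{W,Z}$ is finite and flat, and both its rank and its residue degree are $d$. So it is \'etale. Let $v$ be the divisorial valuation of $\C(W)$ given by the order of vanishing along $Z$. Then $v \circ f^* = v$, with residue degree $d$. Hence $v$ is the only extension of its restriction to $(f^m)^*\C(W)$, for every $m$.

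Let $\pi$ be the contraction of $R$, and $W'$ the normalization of $\pi(W)$ in $\C(W)$. Then $f$ induces an endomorphism of $W'$. Let $(\OO,\mm)$ be the local ring of $W'$ at the centre of $v$. Every preimage of this centre is the centre of an extension of $v$. So $\OO$ is finite over $(f^m)^*\OO$, of rank $d^m$.

In \eqref{fact} we have $TP_Z = dP_Z$ and $T\ell = q\ell$, so $TP' = (d/q^k)P'$. Thus $f$ has degree $d/q^k$ on $\pi(Z)$, and also on the centre of $v$, which is finite over $\pi(Z)$. Set $I_m = (f^m)^*\mm \cdot \OO$. The formula for Hilbert--Samuel multiplicities in a finite extension gives
\begin{equation}\label{mult}
e(I_m) = q^{km} e(\mm).
\end{equation}

On the other hand, by Izumi's theorem \cite{Rees}, any two divisorial valuations centred at $\mm$ are linearly comparable. Applying this to the Rees valuations of $\mm$, we find an integer $c$ such that, for every $i$, each $h \in \OO$ with $v(h) \ge ci$ is integral over $\mm^i$.

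Let $h \in \mm^c$. The $i$-th coefficient of its characteristic polynomial over $(f^m)^*\C(W)$ has the form $(f^m)^*h_i$ with $h_i \in \OO$. By the uniqueness of the extension of $v$, we have $v(h_i) \ge iv(h) \ge ci$. So $h$ is integral over $I_m$. Hence $e(I_m) \le e(\mm^c)$ for all $m$. This contradicts \eqref{mult}, and proves Theorem \ref{rays} (2).

\begin{setup}
{\bf Proof of Theorem \ref{tower}}
\end{setup}

We prove (1) and (2) by induction on $n = \dim X$. If $f$ is quasi-\'etale, take $r=0$. Suppose that the ramification divisor $R_f$ is nonzero.

Choose an ample line bundle $H$ with $H^u$ integral. For $m>0$, let $A$ be an ample $\Q$-divisor with $(f^m)^*A \equiv H$. Then $A^u = (f^*)^{-m}H^u$ is again integral. Moreover,
$$(f^m)^*(K_X+2nA) \equiv K_X + 2nH - \sum_{i=0}^{m-1}(f^i)^*R_f.$$
We fix $m$ so large that the right side has negative degree with respect to $H$. Then $K_X+2nA$ is not pseudo-effective. By \cite[Corollary 1.4.2]{BCHM}, a $(K_X+2nA)$-MMP with scaling of a multiple of $A$ ends with a Fano contraction:
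$$X = X_0 \ratmap \cdots \ratmap X_t \to X_{t+1}.$$
Let $A_i$ be the transform of $A$ on $X_i$, and $R_i$ the ray of the $i$-th step. We have $(K_{X_i}+2nA_i).R_i<0$, and $A_i.R_i>0$ because of the scaling. So $R_i$ is $K_{X_i}$-negative. By \cite{Ka91}, it contains a curve $C_i$ with $-K_{X_i}.C_i \le 2n$. Therefore
\begin{equation}\label{small}
0 < A_i . C_i < 1.
\end{equation}

Assume inductively that a power of $f$ induces an endomorphism of $X_i$, and that $A_i^u$ is integral. If $R_i$ were a unit ray, then $A_i.C_i = A_i^u.C_i$ would be an integer, contrary to \eqref{small}. So $R_i$ is expanding by Theorem \ref{rays}. By Lemma \ref{ext} (3), a further power of $f$ induces an endomorphism of $X_{i+1}$, and $U^1(X_{i+1}) \cong U^1(X_i)$.

If $i<t$, the pushforward $N^1(X_i) \to N^1(X_{i+1})$ is equivariant, so it sends $A_i^u$ to $A_{i+1}^u$. As $A_i^u.R_i = 0$, the class $A_i^u$ comes from a line bundle on the target of the contraction of $R_i$. So $A_{i+1}^u$ is integral, and the induction on $i$ continues.

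The base $X_{t+1}$ is $\Q$-factorial and log terminal (see \cite{Na04} and \cite[Remark 1.5]{Zh}), and has dimension $<n$. The induction on $n$ now gives (1) and (2).

(3) Here $U^1(X_r) = 0$. The polar divisor of a periodic function on $X_r$ has its class in $U^1(X_r)$, so every periodic function is constant. By Lemma \ref{cover} and Proposition \ref{basechange}, there are an equivariant generically finite morphism $\widetilde X \to X_r$ and a fibration $b : \widetilde X \to B$ as in that proposition. By construction, the finite part $X' \to X_r$ of the Stein factorization is quasi-\'etale.

A curve in a fibre of $b$ has a unit class, so its pushforward to $X_r$ vanishes. Hence the birational morphism $\widetilde X \to X'$ contracts all fibres of $b$, and factors through a birational morphism $B \to X'$. A nef and big divisor on an abelian variety is ample, so $B \cong X'$. Thus $X_r$ is $Q$-abelian. This proves Theorem \ref{tower}.

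\begin{setup}
{\bf Proof of Theorem \ref{factor}}
\end{setup}

Suppose that $f^*|U^1(X)$ has infinite order. Take $(X_r,f_r)$ from Theorem \ref{tower}. By Lemma \ref{cover}, $f_r$ lifts to a Galois cover $X'$ of $X_r$, and further to an \'etale endomorphism $\tilde f$ of a resolution $\widetilde X$ of $X'$. The space $U^1(X) \cong U^1(X_r)$ embeds equivariantly in $U^1(\widetilde X)$. So $\LL(\tilde f)$ has an unbounded element by Theorem \ref{etale}. By Lemma \ref{Lf} (3), so has $\LL(f_r) \subseteq \LL(f)$. Now Lemma \ref{Lf} (1) gives $Y$ and $g$.

Conversely, suppose that case (2) of Theorem \ref{main} occurs. Let $D$ be the polar divisor on $X$ of an unbounded element of $\LL(f)$. Then $D \in \DD(f)$, and the divisors $(f^*)^jD$ with $j \in \Z$ have unbounded degrees. The classes of Weil divisors form a lattice in $N^1(X)$ (see \cite[\S 2]{MZ23}). By \ref{slopes}(c), the class of $D$ lies in $U^1(X)$, and its orbit is infinite. This proves Theorem \ref{factor}.

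\begin{setup}
{\bf Proof of Theorem \ref{main}}
\end{setup}

Let $s$ be as in Lemma \ref{period}, and suppose that (2) fails. By Theorem \ref{factor}, $f^*|U^1(X)$ has finite order.

Assume inductively that $X_i$ is $\Q$-factorial, that $f^s$ induces an endomorphism $f_i$ of $X_i$, and that $N^1(X_i)$ embeds equivariantly in $N^1(X)$. Then $f_{i*}$ has finite order on $U_1(X_i)$, so every unit ray of $X_i$ is periodic. By Theorem \ref{rays}, every negative ray of $X_i$ is periodic. By Lemma \ref{period}, it is fixed by $f_{i*}$. Lemma \ref{ext} (3) now carries the three assumptions over to $X_{i+1}$. So (1) holds, and Theorem \ref{main} is proved.

\begin{thebibliography}{99}

\bibitem{BGT} J. P. Bell, D. Ghioca and T. J. Tucker, The dynamical Mordell--Lang problem for Noetherian spaces, Funct. Approx. Comment. Math. {\bf 53} (2015).

\bibitem{BCHM} C. Birkar, P. Cascini, C. D. Hacon and J. McKernan, Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. {\bf 23} (2010).

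\bibitem{CCE} F. Campana, B. Claudon and P. Eyssidieux, Repr\'esentations lin\'eaires des groupes k\"ahl\'eriens: factorisations et conjecture de Shafarevich lin\'eaire, Compos. Math. {\bf 151} (2015); arXiv:1302.5016.

\bibitem{Ca} S. Cantat, Invariant hypersurfaces in holomorphic dynamics, Math. Res. Lett. {\bf 17} (2010).

\bibitem{CL} W. Chang and Y. Luo, Sharp bounds for totally invariant cycles of projective varieties, arXiv:2607.27738.

\bibitem{Fu} O. Fujino, Fundamental theorems for the log minimal model program, Publ. Res. Inst. Math. Sci. {\bf 47} (2011).

\bibitem{FG} O. Fujino and Y. Gongyo, On canonical bundle formulas and subadjunctions, Michigan Math. J. {\bf 61} (2012); arXiv:1009.3996.

\bibitem{GW} H. Gl\"ockner and G. A. Willis, Classification of the simple factors appearing in composition series of totally disconnected contraction groups, J. Reine Angew. Math. {\bf 643} (2010); arXiv:math/0604062.

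\bibitem{GKP} D. Greb, S. Kebekus and T. Peternell, \'Etale fundamental groups of Kawamata log terminal spaces, flat sheaves, and quotients of abelian varieties, Duke Math. J. {\bf 165} (2016).

\bibitem{EGA} A. Grothendieck, \'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie, Publ. Math. IH\'ES {\bf 28} (1966).

\bibitem{HLL} S. Hurder, O. Lukina and W. van Limbeek, Cantor dynamics of renormalizable groups, Groups Geom. Dyn. {\bf 15} (2021).

\bibitem{Ka81} Y. Kawamata, Characterization of abelian varieties, Compos. Math. {\bf 43} (1981).

\bibitem{Ka91} Y. Kawamata, On the length of an extremal rational curve, Invent. Math. {\bf 105} (1991).

\bibitem{KO} S. Kobayashi and T. Ochiai, Meromorphic mappings onto compact complex spaces of general type, Invent. Math. {\bf 31} (1975).

\bibitem{Ko96} J. Koll\'ar, Rational curves on algebraic varieties, Springer, 1996.

\bibitem{Ko07} J. Koll\'ar, Lectures on resolution of singularities, Princeton Univ. Press, 2007.

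\bibitem{KM} J. Koll\'ar and S. Mori, Birational geometry of algebraic varieties, Cambridge Univ. Press, 1998.

\bibitem{Me} S. Meng, Building blocks of amplified endomorphisms of normal projective varieties, Math. Z. {\bf 294} (2020).

\bibitem{MZ18} S. Meng and D.-Q. Zhang, Building blocks of polarized endomorphisms of normal projective varieties, Adv. Math. {\bf 325} (2018).

\bibitem{MZ20} S. Meng and D.-Q. Zhang, Semi-group structure of all endomorphisms of a projective variety admitting a polarized endomorphism, Math. Res. Lett. {\bf 27} (2020).

\bibitem{MZ23} S. Meng and D.-Q. Zhang, Structures theorems and applications of non-isomorphic surjective endomorphisms of smooth projective threefolds, arXiv:2309.07005.

\bibitem{Mu} S. Mukai, Semi-homogeneous vector bundles on an abelian variety, J. Math. Kyoto Univ. {\bf 18} (1978).

\bibitem{Na02} N. Nakayama, Ruled surfaces with non-trivial surjective endomorphisms, Kyushu J. Math. {\bf 56} (2002).

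\bibitem{Na04} N. Nakayama, Zariski-decomposition and abundance, MSJ Memoirs {\bf 14}, 2004.

\bibitem{NZ} N. Nakayama and D.-Q. Zhang, Building blocks of \'etale endomorphisms of complex projective manifolds, Proc. Lond. Math. Soc. {\bf 99} (2009).

\bibitem{Rees} D. Rees, Izumi's theorem, in: Commutative algebra (Berkeley, 1987), Springer, 1989.

\bibitem{Re} C. D. Reid, Endomorphisms of profinite groups, Groups Geom. Dyn. {\bf 8} (2014).

\bibitem{Ze} E. I. Zelmanov, On periodic compact groups, Israel J. Math. {\bf 77} (1992).

\bibitem{Zh} D.-Q. Zhang, Polarized endomorphisms of uniruled varieties, with an appendix by Y. Fujimoto and N. Nakayama, Compos. Math. {\bf 146} (2010); arXiv:0903.1256.

\end{thebibliography}

\end{document}
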